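\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{resA}{Theorem 1 (\ref{eigen})}
\newtheorem*{resB}{Theorem 2 (\ref{main})}
\newtheorem*{resC}{Corollary 3 (\ref{formal})}
\newtheorem*{resD}{Corollary 4 (\ref{betti})}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Expanding branched coverings]{Expanding branched coverings of simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed simply connected PL manifolds admit an expanding branched covering. They are exactly the manifolds whose rational homotopy type has positive weights. In particular, every simply connected compact K\"ahler manifold admits one, as does every closed simply connected PL manifold of dimension between two and six. In each dimension $n\geq4$ there are examples with arbitrarily large second Betti number, so the Shub--Franks--Gromov classification of expanding maps does not extend to branched coverings. The obstruction comes from the transfer of a branched covering. The construction rests on a criterion for extending a map from the boundary of a ball to a branched covering of the ball.
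\end{abstract}

\maketitle

\section{Introduction}

A smooth self-map of a closed manifold is expanding if it stretches all tangent vectors by a definite factor. The problem of finding the manifolds that carry such a map goes back to Shub \cite{Shub}. It was solved by Shub, Franks \cite{Franks} and Gromov \cite{Gromov}: every expanding map is conjugate to an affine endomorphism of an infra-nilmanifold. An expanding map is a covering, so no simply connected manifold occurs.

This changes once the map is allowed to branch. The two-sphere carries the Latt\`es maps and, more generally, the expanding Thurston maps studied by Bonk and Meyer \cite{BM}. Ha\"issinsky and Pilgrim \cite{HP} developed a theory of expanding branched coverings on general spaces, in which expansion means that the components of iterated preimages of small open sets shrink uniformly. The branched form of Shub's problem asks which closed manifolds carry such a map.

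The standard examples in higher dimensions are quotients of affine maps, such as the maps of Latt\`es type constructed by Mayer \cite{Mayer} and by Astola, Kangaslampi and Peltonen \cite{AKP}. The known restrictions concern uniformly quasiregular maps. Kangasniemi and Pankka \cite{KP} found the moduli of their eigenvalues on cohomology. Kangasniemi \cite{Kan} proved that an $n$-manifold with a non-constant, non-injective uniformly quasiregular self-map satisfies $b_j\leq\binom nj$. Rigidity theorems for expanding uniformly quasiregular maps were proved by Ha\"issinsky and Pilgrim \cite[Section~4.4]{HP} and by Li, Pankka and Zheng \cite{LPZ}. All of these results use conformal geometry. To our knowledge, no criterion was available for the topological problem in any dimension $n\geq4$, and it was not known whether the Betti numbers must be bounded in terms of $n$.

In this paper we solve the problem for simply connected PL manifolds, and so in particular for smooth ones. The answer depends only on the rational homotopy type, and it imposes no bound on the Betti numbers. We do not treat non-trivial fundamental groups. We also do not claim that our maps are postcritically finite, or that they satisfy the additional bounded degree axiom of \cite{HP}.

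\section{Statement of Results}

\subsection{The action on cohomology}
A \emph{branched covering} of a closed manifold $M$ is a continuous open map $f:M\to M$ with finite fibres. It is \emph{expanding} if $M$ has a finite cover $\mathcal U$ by connected open sets such that the diameters of the components of $f^{-k}(U)$, $U\in\mathcal U$, tend uniformly to zero as $k\to\infty$. This is the expansion axiom of \cite{HP}.

\begin{resA}
Let $f$ be an expanding branched covering of a closed connected oriented PL manifold $M$. For $j\geq1$, every eigenvalue of $f^*$ on $H^j(M;\R)$ has modulus greater than one.
\end{resA}

\subsection{The classification}
A simply connected space has \emph{positive weights} if its Sullivan minimal model has generators $x_i$ and integers $w_i\geq1$ such that $x_i\mapsto t^{w_i}x_i$ defines an endomorphism of the model for every $t\in\mathbb Q$; see \cite{BMSS,Manin}. Our main result says that Theorem~1 is the only obstruction.

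\begin{resB}
For a closed simply connected PL manifold $M$ of dimension $n\geq2$, the following are equivalent.
\begin{enumerate}
\item $M$ admits an expanding branched covering.
\item Some continuous map $M\to M$ has all its eigenvalues on $H^j(M;\R)$, $j\geq1$, of modulus greater than one.
\item $M$ has positive weights.
\item For every $\lambda>1$, $M$ admits a Lipschitz expanding branched covering which multiplies the length of every path by at least $\lambda$.
\end{enumerate}
\end{resB}

Since $\lambda$ is arbitrary, lengths may be measured in any polyhedral metric, or in any Riemannian metric if $M$ is smooth.

\subsection{Applications}

\begin{resC}
Every closed simply connected formal PL manifold of dimension at least two admits an expanding branched covering. This applies to all closed simply connected PL manifolds of dimension between two and six, and to all simply connected compact K\"ahler manifolds of positive dimension.
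\end{resC}

\begin{resD}
For every $n\geq4$ there are closed $n$-manifolds with arbitrarily large $b_2$ that admit expanding branched coverings. When $b_2>\binom n2$, such a manifold receives no map of non-zero degree from an $n$-dimensional nilmanifold.
\end{resD}

The K3 surface is an example for both corollaries.

\section{Methods}

\subsection{Motivation}
Triangulate $M$ finely, and divide each $n$-simplex into a tiny central core and a collar. Suppose the collars are mapped to $M$ according to finitely many fixed patterns. They are then expanded, because the simplices are small. The cores can be expanded as much as we like by shrinking them, however complicated the map is on them. So what remains is a question with no metric content: when does a map from the boundary of a ball to $M$ extend to a branched covering of the ball?

If $M$ is a sphere, Alexander's trick \cite{Alex} replaces each negatively oriented simplex by its complement. For other targets this changes the topology of the source. We cancel negative simplices against positive sheets instead, and so we must supply every core with enough of these.

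\subsection{Filling a ball}
Proposition~\ref{fill} shows that the extension exists when the positive sheets sufficiently outnumber the negative ones over every point of $M$. The cancellation creates summands $S^1\times S^{n-1}$, which we remove by surgeries realized by changes of the branch set. This way of realizing surgery goes back to Montesinos \cite{Mont}. For the construction of branched coverings between given manifolds, see \cite{BE,Ed} in dimension three and \cite{BPZ} in dimension four.

\subsection{Supplying positive sheets}
We iterate a map as in Theorem~2(2). By Poincar\'e duality, the degree grows faster than the action on the rest of the homology. We realize this difference by a count of simplices, using a normal form modelled on the fitted maps of Shub and Sullivan \cite{SS}. Berdnikov, Guth and Manin \cite{BGM} study the related problem of efficiency in terms of Lipschitz constants. Almost all of our negative simplices lie over a neighbourhood of a spine of $M$. Using many spines in general position spreads them thinly enough for Proposition~\ref{fill} to apply.

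\section{Organization}
Section~\ref{background} fixes notation and lists the standard results we use. Theorem~1 is proved in Section~\ref{cohomology}, and the filling criterion in Section~\ref{fillings}. In Section~\ref{models} we put a self-map into normal form and count simplices. Section~\ref{construction} contains the construction and the proof of Theorem~2. The corollaries are proved in Section~\ref{applications}.

\section{Background}\label{background}

Throughout, $M$ is a closed connected oriented PL $n$-manifold. We realize it as a polyhedron in a Euclidean space and use the induced distance. Subdivisions are linear.

\subsection{Branched coverings}
A branched covering $f:M\to M$ has a local index $i(x,f)\geq1$ at each point. If $U$ is open and connected and $W$ is a component of $f^{-1}(U)$, then $\sum_{x\in W\cap f^{-1}(y)}i(x,f)$ does not depend on $y\in U$. The sum over a whole fibre is $|\deg f|$. See \cite{Vai} and \cite[Section~2.1]{HP}.

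A PL map is \emph{non-degenerate} if its fibres are finite. A non-degenerate PL map from a compact oriented $n$-manifold to $M$ is \emph{positive} if it preserves orientation on every $n$-simplex of a triangulation in which it is simplicial. A positive map has positive local degree at each interior point, so it is open there. It is a local homeomorphism at interior points off the $(n-2)$-skeleton. Interior points at which it is a local homeomorphism will be called \emph{regular}.

\subsection{PL topology}
Besides regular neighbourhood theory, we use the following facts. The first three can be found in \cite{RS}, and the last is the theorem of \cite{Zee}.
\begin{itemize}
\item \emph{General position.} A map from a compact polyhedron of dimension at most $n$ to an $n$-manifold, PL and non-degenerate on a subpolyhedron, is homotopic relative to that subpolyhedron to a non-degenerate PL map.
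\item \emph{The disc theorem.} Two orientation-preserving PL embeddings of a finite disjoint union of $n$-balls in the interior of a connected oriented $n$-manifold, $n\geq2$, are ambient isotopic.
\item \emph{Unknotting.} Homotopic embedded PL circles in the interior of a manifold of dimension at least four are ambient isotopic.
\item \emph{Relative simplicial approximation.} A map of finite complexes that is simplicial on a subcomplex $A$ is homotopic relative to $A$ to a map that is simplicial on a subdivision of the source which leaves $A$ undivided.
\end{itemize}

We fix a triangulation $T_0$ of $M$ and an $n$-simplex $E$ of $T_0$, and write $M^\circ=M\setminus\inte E$. The barycentric subdivision of $T_0$ is denoted $T$.

\section{The action of an expanding branched covering on cohomology}\label{cohomology}

We use the transfer of a branched covering \cite{Smith} in its sheaf-theoretic form.

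\begin{thm}\label{eigen}
Let $f:M\to M$ be an expanding branched covering. For $j\geq1$, every eigenvalue of $f^*$ on $H^j(M;\R)$ has modulus greater than one.
\end{thm}

\begin{proof}
Put $d=|\deg f|$. The formula
\[
\operatorname{tr}_k(s)(y)=d^{-k}\sum_{f^k(x)=y}i(x,f^k)s(x)
\]
defines a morphism of sheaves $(f^k)_*\R\to\R$ which is left inverse to the natural map $\R\to(f^k)_*\R$. Since $f^k$ is closed with finite fibres, $H^*(M;(f^k)_*\R)=H^*(M;\R)$. Hence $f^*$ is injective, therefore invertible, and $\operatorname{tr}_k$ induces $(f^*)^{-k}$.

Expansion passes to refinements of $\mathcal U$, so we may take $\mathcal U=\{U_v\}$ to be the open vertex stars of a triangulation. For each $j$-simplex $\sigma$ choose a point $y_\sigma\in U_\sigma=\bigcap_{v\in\sigma}U_v$, and define the probability measure
\[
\mu_{k,\sigma}=d^{-k}\sum_{f^k(x)=y_\sigma}i(x,f^k)\,\delta_x .
\]
Pass to a subsequence along which each $\mu_{k,\sigma}$ has a weak limit $\mu_\sigma$. Cover $M$ by finitely many open metric balls, each with closure in some $U_v$ and with boundary of measure zero for every $\mu_\sigma$. Assign such a vertex $v$ to each ball, and let $\pi(x)$ be the vertex assigned to the first ball containing $x$. Then $\pi$ is locally constant off a closed set $D$ with $\mu_\sigma(D)=0$ for all $\sigma$.

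Represent $\alpha\in H^j(M;\R)$ by an alternating \v Cech cocycle $c$ on $\mathcal U$. Choose a point $x_W$ in each component $W$ of each $f^{-k}(U_v)$. For large $k$ we have $W\subseteq U_{\pi(x_W)}$, so
\[
c_k(W_0,\dots,W_j)=c\big(\pi(x_{W_0}),\dots,\pi(x_{W_j})\big)
\]
also represents $\alpha$. We may read $c_k$ as a cocycle on $\mathcal U$ with coefficients in $(f^k)_*\R$. Its value on $\sigma=(v_0,\dots,v_j)$ is the function $x\mapsto c_k(W_0(x),\dots,W_j(x))$ on $f^{-k}(U_\sigma)$, where $W_l(x)$ is the component of $f^{-k}(U_{v_l})$ containing $x$. Thus $(f^*)^{-k}\alpha$ is represented by the cocycle
\[
\sigma\longmapsto\int c_k(W_0(x),\dots,W_j(x))\,d\mu_{k,\sigma}(x).
\]
The integrand is bounded independently of $k$. It vanishes when the sets $W_l(x)$ all miss $D$, because then the arguments of $c$ coincide and $j\geq1$. These sets shrink uniformly and $\mu_\sigma(D)=0$, so the integral tends to zero along our subsequence. Hence $(f^*)^{-k}\to0$ on $H^j(M;\R)$ along a subsequence, which proves the theorem.
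\end{proof}

The next statement relates this condition to weights. It is a short deduction from \cite{BMSS} and \cite{Manin}.

\begin{prop}\label{weights}
If $M$ is simply connected, conditions (2) and (3) of Theorem~2 are equivalent.
\end{prop}

\begin{proof}
If a finite simply connected complex has positive weights, then $x_i\mapsto t^{w_i}x_i$ is induced by a self-map of the complex for some integer $t>1$ \cite[Theorem~A]{Manin}. The eigenvalues in positive degrees are positive powers of $t$.

Conversely, a map as in (2) induces an automorphism $A$ of the complexified minimal model $\Lambda V$. Let $\mu_1,\dots,\mu_s$ be its eigenvalues on cohomology of positive degree. The sequences
\[
H^j(\Lambda V)\to V^j\to H^{j+1}(\Lambda V^{<j})
\]
are exact. By induction on $j$, every eigenvalue of $A$ in positive degree is therefore a non-empty product of the $\mu_l$.

Let $\Gamma$ be the multiplicative group generated by the $\mu_l$. The homomorphism $\log|\cdot|:\Gamma\to\R$ is positive on each $\mu_l$. Approximating it by a rational one and clearing denominators gives $w:\Gamma\to\mathbb Z$ with the same property. Give the generalized $\mu$-eigenspace of $A$ the weight $w(\mu)$. This grading respects products and the differential, and it is positive in positive degrees. So the model has positive weights over $\mathbb C$. Having positive weights is independent of the ground field \cite[Theorem~2.7]{BMSS}.
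\end{proof}

\section{Positive fillings of balls}\label{fillings}

From now until Theorem~\ref{main}, $M$ is simply connected and $n\geq4$.

\subsection{Two modifications}
Let $f:W\to M$ be a positive map. A \emph{simple branch point} is an interior point near which $f$ is PL equivalent to the standard double covering of an $n$-ball, branched along an unknotted $(n-2)$-ball.

Suppose two disjoint balls in $\inte W$ are mapped homeomorphically onto the same ball $B$. Cut both along the preimages of a standard $(n-1)$-disc $D\subset\inte B$ and reglue crosswise. We call this a \emph{crossing}. The new map is positive and has simple branch points over $\partial D$. The two balls have been replaced by the double cover of $B$ branched along $\partial D$, which is a tube $S^{n-1}\times[0,1]$.

\begin{defn}
A \emph{hinge} is a pair of paths $\delta,\delta':[0,1]\to\inte W$ with $f\delta=f\delta'$, starting at a common simple branch point, such that $\delta(t)$ and $\delta'(t)$ are distinct regular points for $t>0$. A \emph{closed hinge} is defined in the same way, except that the paths also end at a common simple branch point.
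\end{defn}

A closed hinge determines a loop in $W$. Given finitely many closed hinges, we can perturb their images, sliding the endpoints along the branch values, so that the images become disjoint PL arcs. The perturbations lift, and the loops become disjoint embedded circles.

\begin{lemma}\label{surgery}
Suppose the image of a closed hinge is a PL arc. Then a manifold obtained by surgery on its circle admits a positive map to $M$ which agrees with $f$ outside a given neighbourhood of the circle.
\end{lemma}

\begin{proof}
Over a thin regular neighbourhood of the arc, a neighbourhood of the circle is the double cover of a ball branched along two parallel $(n-2)$-discs. Replace the discs by the annulus obtained by joining them with a tube along the arc. The covering over the boundary of the ball does not change.

To identify the effect on the source, use coordinates $(a,b,z)\in\R\times\R\times\R^{n-2}$ and the double covers
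\[
(u+iv)^2=a^2-|z|^2-t+ib .
\]
For $t>0$ the branch set consists of the two discs, and for $t<0$ it is the annulus. Eliminating $b=2uv$ identifies the total space with the level set $a^2+v^2-u^2-|z|^2=t$. Passing through $t=0$ is surgery on the circle $a^2+v^2=t$, $u=0$, $z=0$. This circle is the preimage of the arc joining the discs.
\end{proof}

Let $W$ be an oriented manifold obtained from a ball $H$ by removing pairs of disjoint interior balls and joining each pair of boundary spheres by a tube. Then $\pi_1(W)$ is free, with one generator for each tube. Surgery on a circle freely homotopic to such a generator removes that tube and restores the two balls. Indeed, by unknotting we may take the circle to be $S^1\times\{\mathrm{pt}\}$ in the corresponding summand $S^1\times S^{n-1}$, and surgery with any framing turns this summand into a sphere. The effect on $\pi_1$ is to kill the generator.

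\subsection{Spare sheets}
Choose PL balls $B_1,\dots,B_p\subset M$ whose interiors cover $M$, no two of which cover $M$. Put $B_0=B_1$.

\begin{lemma}\label{spare}
There are a non-degenerate PL map $\zeta:E\to M$, equal to the inclusion on $\partial E$, and a compact PL $n$-submanifold $Z\subset\inte E$ on which $\zeta$ is positive, with the following properties.
\begin{enumerate}
\item $Z$ contains disjoint balls $Z_0,\dots,Z_p$, and $\zeta$ maps $Z_i$ homeomorphically onto $B_i$.
\item For $i\neq j$ and each component $\Omega$ of $\inte B_i\cap\inte B_j$, there is a hinge in $\inte Z$ whose two paths end in $Z_i$ and $Z_j$, over a point of $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first build $Z$ abstractly, starting with disjoint copies $Z_i$ of the $B_i$. For each of the finitely many triples $(i,j,\Omega)$, choose a generic arc from a point outside $B_i\cup B_j$ to a point of $\Omega$. Take a double branched cover of a small ball around the initial point. Join it to $Z_i$ by a $1$-handle mapped onto a thin neighbourhood of the arc, up to the last point at which the arc enters $B_i$. Starting from the other sheet of the double cover, join it to $Z_j$ in the same way.

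The result is an oriented manifold $Z$ made of $0$- and $1$-handles, with a positive map to $M$ satisfying (1) and (2). Embed $Z$ in $\inte E$, preserving orientation. Since $Z$ is homotopy equivalent to a graph and $M$ is simply connected, our map is homotopic to the inclusion $Z\subset M$. Homotopy extension and general position give $\zeta$.
\end{proof}

Fix a triangulation of $E$ in which $Z$ is a subcomplex and $\zeta$ embeds every simplex. Let $C_0$ be one more than its number of $n$-simplices.

\subsection{The filling criterion}
A \emph{tiled map} is a PL map $g:H\to M$ from an oriented $n$-ball, together with a decomposition of $H$ into finitely many PL $n$-balls with disjoint interiors, each embedded by $g$. These balls are the \emph{tiles}. A tile is positive or negative according to whether $g$ preserves or reverses its orientation.

\begin{prop}\label{fill}
Let $g:H\to M$ be a tiled map. Suppose there are disjoint collections $\mathcal G_0,\dots,\mathcal G_n$ of positive tiles such that, for every $j$ and every $y\in M$,
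\begin{equation}\label{surplus}
\#\{G\in\mathcal G_j:y\in\inte g(G)\}\ \geq\ \#\{\text{negative tiles }b:y\in g(b)\}+C_0 .
\end{equation}
Then $g|_{\partial H}$ extends to a positive map $H\to M$.
\end{prop}

\begin{proof}
\emph{Step 1: inserting spare sheets.} Choose $G\in\mathcal G_0$. By the disc theorem we may compose $g$ with an orientation-preserving PL homeomorphism of $M$ and assume that $g(G)=E$. Replace $g$ on $G$ by $\zeta\circ g$, tile $G$ using the fixed triangulation of $E$, and remove $G$ from $\mathcal G_0$. Now $H$ contains a copy of $Z$, and \eqref{surplus} holds without the term $C_0$.

\emph{Step 2: removing the negative tiles.} Triangulate $M$ so that the images of all tiles are subcomplexes. For a simplex $\tau$ with barycentre $\hat\tau$, let $N_\tau$ be the closed star of $\hat\tau$ in the second barycentric subdivision. The $N_\tau$ cover $M$, have disjoint interiors, and are disjoint for distinct simplices of the same dimension. If $b$ is a negative tile, the sets $N_\tau\cap g(b)$ with $\tau\subseteq g(b)$ are $n$-balls. Their preimages divide $b$ into balls, which we call \emph{negative pieces}.

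Fix $\tau$, of dimension $j$. By the inequality at $y=\hat\tau$, we can assign distinct tiles $G\in\mathcal G_j$ with $\hat\tau\in\inte g(G)$ to the negative pieces belonging to $\tau$. Each such tile satisfies $N_\tau\subset\inte g(G)$. So every negative piece $e$ has a partner ball $e'$, in the interior of its assigned tile, with $g(e')=g(e)$. The partners are pairwise disjoint, since two in the same tile belong to distinct simplices of the same dimension.

Remove the interiors of all $e$ and $e'$, and glue $\partial e$ to $\partial e'$ by $(g|_{e'})^{-1}\circ g$. Call the resulting polyhedron $W$. Choose disjoint outer collars of the spheres $\partial e'$ inside their tiles. In $W$, the collar of $\partial e'$ takes the place of an inner collar of $\partial e$. Hence $W$ is the manifold obtained from $H$ by removing a smaller ball from each $e$ and a larger ball around each $e'$, and joining them by a tube. These balls are pairwise disjoint and miss $Z$.

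The orientations match because $e$ is negative and $e'$ is positive. Thus $g$ induces a positive map $f:W\to M$ with the same boundary values. Every loop in $Z$ is null-homotopic in $W$, since it lies in a ball with finitely many balls removed.

\emph{Step 3: removing the tubes.} Let $x_0\in Z_0$ and $x_1\in Z_1$ be the endpoints of a hinge from Lemma~\ref{spare}(2). Represent the generators of $\pi_1(W)$ given by the tubes by loops $\gamma_l$ based at $x_0$. We can choose them to consist of regular points and to miss the balls $Z_1,\dots,Z_p$.

Cut each $f\gamma_l$ into segments, each lying in some $\inte B_i$ with $i\geq1$. Arrange that the first and last indices are $1$ and that consecutive indices differ. Lift each segment to the corresponding $Z_i$. At a cut point $y$ between indices $i$ and $j$, take the hinge for the component $\Omega$ of $\inte B_i\cap\inte B_j$ containing $y$. Prolong it, in both $Z_i$ and $Z_j$, along a path in $\Omega$ to $y$. By general position we may assume that the cut points are distinct, and that the images of all our paths meet them only as just prescribed.

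At each cut point $y$, make a crossing between $Z_i$ and $Z_j$ along a small disc $D$ transverse to $f\gamma_l$. This adds a tube, and a new generator $t_y$ of the fundamental group. Let the prolonged hinge end on $\partial D$ instead of at $y$. It becomes a closed hinge $c_y$ which passes once through the new tube and otherwise stays in $Z$. So it represents $t_y^{\pm1}$.

The crossings join the lifted segments into a loop $\gamma_l'$ based at $x_1$, with $f\gamma_l'=f\gamma_l$. This loop is disjoint from $\gamma_l$. Follow the hinge to $(x_0,x_1)$, then the pair $(\gamma_l,\gamma_l')$, and then the same hinge backwards. This gives a closed hinge $c_l$. Modulo the $t_y$, its loop is conjugate to $\gamma_l$.

Perturb all the $c_y$ and $c_l$ so that their images are disjoint arcs, and apply Lemma~\ref{surgery} in disjoint neighbourhoods. The surgeries on the $c_y$ remove the new tubes. The surgeries on the $c_l$ then remove the old ones. The resulting manifold is PL homeomorphic to $H$ relative to the boundary, and it carries the required positive map.
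\end{proof}

\section{Self-maps with few simplices}\label{models}

In this section we assume that $M$ has a self-map $\varphi$ as in Theorem~2(2). Replacing it by its square, we take $\deg\varphi>1$.

\subsection{A normal form}
We shall use a finite simplicial complex $X$ with subcomplexes $X_0\subseteq\dots\subseteq X_n=X$, where $X_0$ is a point. Some disjoint closed $j$-simplices in $X_j\setminus X_{j-1}$ are \emph{marked}. We write $X_j^\circ$ for the complement in $X_j$ of their interiors.

\begin{lemma}\label{normal}
There are such a complex $X$, a subdivision $X'$, a simplicial map $\Phi:X'\to X$ fixing $X_0$, and integers $d>a\geq1$ with the following properties.
\begin{enumerate}
\item There is one marked $n$-simplex $\Delta$. There are maps $\psi_0:M\to X$ and $\chi:X\to M$ which restrict to inverse affine bijections between $E$ and $\Delta$, and which send $M^\circ$ and $X_n^\circ$ into each other.
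\item $\Phi(X_j^\circ)\subseteq X_{j-1}$ for $j\geq1$.
\item The interior of each marked $j$-simplex contains disjoint closed $j$-simplices of $X'$, called \emph{laps}, each mapped onto a marked $j$-simplex. The complement of the open laps is mapped into $X_j^\circ$.
\item A marked simplex of dimension less than $n$ contains at most $a$ laps. The simplex $\Delta$ contains exactly $d$ laps, and $\Phi$ preserves their orientations.
\end{enumerate}
\end{lemma}

\begin{proof}
The manifold $M^\circ$ is simply connected, its homology vanishes above degree $n-2$, and $H_{n-2}(M^\circ)$ is free. By \cite[Proposition~4C.1]{Hat}, it is homotopy equivalent to a finite CW complex $Y$ of dimension at most $n-2$ with one vertex and no $1$-cells. Then $M\simeq Y\cup e^n$. We regard $\varphi$ as a cellular self-map of this complex, so that it preserves $Y$.

By Poincar\'e duality, the eigenvalues of $\varphi$ in degree $j$ are the numbers $\deg\varphi/\mu$, where $\mu$ runs over the eigenvalues in degree $n-j$. So the spectral radius on $H_*(Y;\R)$ is less than $\deg\varphi$.

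The chain self-maps of the reduced cellular chain complex $C_*(Y)$ form a lattice. The null-homotopic ones have finite index among those inducing zero on real homology. Hence every chain map is chain homotopic to one whose entries are at most a constant times $1+\|A\|$, where $A$ is its action on real homology. For $\varphi^m$ this bound is $o((\deg\varphi)^m)$. A chain homotopy can be realized cell by cell by a cellular homotopy, because $\pi_{j+1}(Y^{j+1},Y^j)=C_{j+1}(Y)$ for $j\geq2$. We can therefore replace $\varphi$ by a map homotopic to a high iterate, of degree $d$, for which the image of each cell in $C_*(Y)$ has $\ell^1$-norm at most some $a$ with $1\leq a<d$.

As in \cite[Theorem~2C.5]{Hat}, replace each cell of $Y\cup e^n$ by a triangulated ball attached through a simplicial mapping cylinder. Mark an interior top-dimensional simplex of each ball. This gives $X$, with $X_j$ equivalent to the $j$-skeleton and with $X_j^\circ$ deformation retracting to $X_{j-1}$. The equivalence $M^\circ\simeq X_n^\circ$ matches $\partial E$ with $\partial\Delta$ up to homotopy, so (1) follows by homotopy extension.

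We obtain $\Phi$ by filtration-preserving homotopies, inductively on $j$. First deform the map on $X_j^\circ$ into $X_{j-1}$, and make it simplicial there relative to $X_{j-1}$. Each marked $j$-simplex now represents an element of $\pi_j(X_j,X_j^\circ)$. By the Hurewicz theorem, this group is free abelian on the marked $j$-simplices. So, relative to the boundary, we can arrange that the map is affine on disjoint interior simplices, as many as the $\ell^1$-norm of this element, and that it sends their complement into $X_j^\circ$. Their orientations are given by the signs of the coefficients. Relative simplicial approximation on this complement, with target $X_j^\circ$, completes the step.
\end{proof}

We count the point $X_0$ as a marked simplex and as a lap. By relative simplicial approximation, we may assume that $\chi$ is simplicial from a subdivision $X''$ of $X$ to $T_0$, with $\Delta$ undivided.

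\subsection{Counting simplices}
Let $\psi:L\to X$ be a simplicial map from a finite complex, and let $k\geq1$. The \emph{itinerary} of $x\in L$ is the list of open simplices containing
\[
x\ \text{ in }L,\qquad \Phi^i\psi(x)\ \text{ in }X'\quad(0\leq i<k),\qquad \Phi^k\psi(x)\ \text{ in }X''.
\]
The sets of points with a given itinerary are the open cells of a subdivision of $L$ into convex polytopes. Let $L_k$ be its barycentric subdivision. The map $\chi\Phi^k\psi$ sends each open cell into an open simplex of $T_0$. Sending the barycentre of the cell to the barycentre of that simplex defines a simplicial map $g_k:L_k\to T$.

\begin{lemma}\label{count}
Let $\sigma$ be a simplex of $L$.
\begin{enumerate}
\item If $\psi(\sigma)\subseteq X_n^\circ$, then $L_k$ has $o(d^k)$ simplices in $\sigma$.
\item If $\psi$ maps $\sigma$ bijectively onto $\Delta$, then $L_k$ has at most $C_1d^k$ simplices in $\sigma$, where $C_1$ does not depend on $L$, $\psi$ or $k$. Moreover, $\sigma$ contains $d^k$ disjoint balls which $g_k$ maps homeomorphically onto $E$, with the same orientation as $\chi\psi|_\sigma$. The rest of $\sigma$ is mapped into $M^\circ$.
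\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{normal}(2) and (3), an orbit which is not in an open lap passes to a lower level of the filtration within two steps. So at most $2n$ of the entries in $X'$ of an itinerary are not laps. A lap of dimension less than $n$ can be followed by at most $a$ different laps. It follows that there are $O((k+1)^{2n}a^k)$ itineraries starting in $X_n^\circ$, and this is $o(d^k)$.

For itineraries starting in $\Delta$, let $k-l$ be the number of initial entries that are $n$-dimensional laps. Their number is then at most a constant times
\[
\sum_{l=0}^k d^{k-l}(l+1)^{2n}a^l=O(d^k).
\]

A simplex of $L_k$ is a chain of cells, so it remains to bound the number of faces of a cell independently of $k$. Each entry in the itinerary of a face is a face of the corresponding entry for the cell. Suppose two consecutive entries for the cell are laps. Then the first of them is the same for the face. Indeed, the boundary of the first lap is mapped to the boundary of a marked simplex, which misses the second closed lap. So only a bounded number of entries can differ, and the counts follow.

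The $d^k$ balls are the closures of the cells whose entries in $X'$ are all $n$-dimensional laps. Each is a simplex mapped affinely onto $E$ by $\chi\Phi^k\psi$, and its faces are cells. So $g_k$ is an isomorphism of their barycentric subdivisions. All other cells are mapped into $M^\circ$.
\end{proof}

\subsection{Removing degeneracies}

\begin{lemma}\label{nondeg}
There are a subdivision $T_1$ of $T$ and a constant $C_2$ with the following property. Let $g:L\to T$ be simplicial, with $\dim L\leq n$. Then there are a subdivision $L'$, with at most $C_2$ simplices in each simplex of $L$, and a non-degenerate simplicial map $g':L'\to T_1$ such that:
\begin{enumerate}
\item $g'=g$ on each simplex on which $g$ is injective;
\item $g'(\sigma)\subseteq M^\circ$ whenever $g(\sigma)\subseteq M^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a compact polyhedron $\Sigma$ with one $j$-simplex for each sequence $(v_0,\dots,v_j)$, $j\leq n$, of vertices of $T$ that span a simplex. Repetitions are allowed, and faces are obtained by deleting terms. There is a natural PL map $\Sigma\to M$. By general position and homotopy extension, we can make it non-degenerate while fixing it on the simplices without repetitions and keeping the part over $M^\circ$ inside $M^\circ$. Subdivide $\Sigma$ and $T$ so that the new map is simplicial. This determines $C_2$ and $T_1$.

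After ordering the vertices of $L$, the map $g$ lifts to a map $L\to\Sigma$ which identifies each open simplex with an open simplex of the same dimension. Pull back the subdivision of $\Sigma$ and compose with the new map.
\end{proof}

\section{The construction of expanding branched coverings}\label{construction}

\subsection{Collars and spines}
We write $T_1^{(j)}$ for the $j$-skeleton of $T_1$. The first lemma is a variant of Alexander's trick.

\begin{lemma}\label{collar}
There is a non-degenerate PL map $P:T_1^{(n-2)}\times[0,1]\to M$ with $P(y,0)=y$ and the following property. For each $(n-1)$-simplex $\tau$ of $T_1$ and each orientation of $\tau\times[0,1]$, there is a positive map $P_\tau^\pm:\tau\times[0,1]\to M$ which agrees with $P$ on $\partial\tau\times[0,1]$ and satisfies $P_\tau^\pm(y,0)=y$.
\end{lemma}

\begin{proof}
Choose $P$ by general position. The values of $P_\tau^\pm$ are then prescribed on a disc in the boundary of $\tau\times[0,1]$. Extend them to a non-degenerate PL map, and triangulate so that it is simplicial.

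Let $\sigma$ be a negatively oriented $n$-simplex with image $\bar\sigma$, and let $B$ be a regular neighbourhood of $\bar\sigma$. Keeping the map on $\partial\sigma$, send an inner collar of $\partial\sigma$ homeomorphically onto $B\setminus\inte\bar\sigma$, and delete the rest of $\sigma$. This is orientation-preserving. Doing so for every such $\sigma$ gives a positive map on a ball with holes.

Join the holes to $\inte\tau\times\{1\}$ by disjoint arcs, and remove regular neighbourhoods of these arcs. What remains is PL homeomorphic to $\tau\times[0,1]$ relative to the prescribed disc.
\end{proof}

\begin{lemma}\label{spines}
For every $r$ there are PL homeomorphisms $h_1,\dots,h_r$ of $M$, isotopic to the identity, such that each point lies in at most $n$ of the sets $h_i(M^\circ)$.
\end{lemma}

\begin{proof}
The manifold $M^\circ$ is a regular neighbourhood of a polyhedron of dimension at most $n-1$. Move $r$ copies of this polyhedron into general position by ambient isotopies. Then no $n+1$ of them have a common point, and the same holds for sufficiently small regular neighbourhoods. Each of these neighbourhoods is ambient isotopic to $M^\circ$.
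\end{proof}

\subsection{Filling a fine triangulation}
Let $K$ be a subdivision of $T_0$. We call its $n$-simplices \emph{chambers}. Suppose $g$ is a non-degenerate simplicial map from a subdivision of $K^{(n-1)}$ to $T_1$. For a chamber $c$, orient $\partial c\times[0,1]$ as an inner collar of $c$, with $\partial c$ at $s=0$. Define
\[
p_c:\partial c\times[0,1]\to M,\qquad p_c(x,s)=P_\tau^\pm(g(x),s).
\]
Here $x$ lies in an $(n-1)$-simplex mapped onto $\tau$, and the sign is chosen to make the map positive. The pieces agree on their overlaps by Lemma~\ref{collar}.

\begin{prop}\label{chambers}
Suppose condition (2) of Theorem~2 holds. For every $K$ there is a map $g$ as above such that each chamber $c$ admits a positive map $F_c:c\to M$ with $F_c(x)=p_c(x,1)$ for $x\in\partial c$.
\end{prop}

\begin{proof}
Choose $r$ with
\begin{equation}\label{r}
r-n>2n(n+1)C_1C_2,
\end{equation}
and take $h_1,\dots,h_r$ from Lemma~\ref{spines}. By general position, there are non-degenerate PL homotopies $Q_i:T_1^{(n-1)}\times[0,1]\to M$ from the inclusion to $h_i$.

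Choose $q$ so that $d^q$ is at least $r(n+1)$ times the number of chambers. Place $d^q$ disjoint linear $n$-simplices, called \emph{blocks}, in the interiors of the chambers, with at least $r(n+1)$ in each. The map $\Phi^q\psi_0$ sends $d^q$ disjoint simplices affinely onto $\Delta$, preserving orientation, and sends the rest of $M$ into $X_n^\circ$. By the disc theorem, we can precompose it with a homeomorphism so that these simplices become the blocks.

Relative simplicial approximation now gives a subdivision $L$ of $K$ and a simplicial map $\psi:L\to X$. Each block is a simplex of $L$ mapped onto $\Delta$ with positive orientation, and all other simplices are mapped into $X_n^\circ$. All these choices are made before $k$.

Apply Lemma~\ref{nondeg} to $g_k:L_k\to T$, and call the result $g$. By Lemma~\ref{count}:
\begin{itemize}
\item there are $o(d^k)$ simplices outside the interiors of the blocks;
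\item there are at most $C_1C_2d^k$ simplices in each block;
\item each block contains $d^k$ disjoint balls, which we call \emph{sheets}, mapped homeomorphically onto $E$ with positive orientation, and the rest of the block is mapped into $M^\circ$.
\end{itemize}

Fix a chamber $c$. Label its blocks by pairs $(i,j)$ with $1\leq i\leq r$ and $0\leq j\leq n$. We can do this so that each label is used between $m$ and $2m$ times, for some $m\geq1$. Build a ball $H$ and a map $H\to M$ as follows.
\begin{itemize}
\item Outside the blocks of $c$, use $g$.
\item On a block $\beta$ with label $(i,j)$, use $h_i\circ g$. Insert a collar $\partial\beta\times[0,1]$ around it, mapped by $Q_i(g(x),s)$.
\item Attach $\partial c\times[0,1]$ to the outside of $c$ along $s=0$, and map it by $p_c$.
\end{itemize}
The boundary values are $p_c(\cdot,1)$. As tiles we take the sheets, the other $n$-simplices in $c$, and the simplices obtained in the collars from fixed triangulations for the maps $Q_i$ and $P_\tau^\pm$. Only $o(d^k)$ tiles lie outside the blocks. Let $\mathcal G_j$ consist of the sheets in blocks whose second label is $j$.

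Let $y\in M$. A negative tile in a block with first label $i$ has its image in $h_i(M^\circ)$, and $y$ lies in at most $n$ of these sets. So the number of negative tiles whose image contains $y$ is at most
\[
2mn(n+1)C_1C_2\,d^k+o(d^k).
\]
On the other hand, $y\in\inte h_i(E)$ for at least $r-n$ values of $i$. So, for each $j$, it lies in the interior of the image of at least $(r-n)m\,d^k$ members of $\mathcal G_j$.

By \eqref{r}, inequality \eqref{surplus} holds in every chamber once $k$ is large. Apply Proposition~\ref{fill}, and identify $H$ with $c$ by a PL homeomorphism sending $(x,1)$ to $x$.
\end{proof}

\subsection{Expansion}

\begin{prop}\label{expand}
If condition (2) of Theorem~2 holds, then so does condition (4).
\end{prop}

\begin{proof}
Choose a subdivision $T_2$ of $T_1$ and compatible triangulations of the prisms $\tau\times[0,1]$ so that all the $P_\tau^\pm$ are simplicial to $T_2$. These choices do not involve $K$.

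There is a constant $C_3$ such that every subset of $M$ of sufficiently small diameter $\rho>0$ lies in a ball $B(y,R)$, $R\leq C_3\rho$, which is contained in the open star of the simplex of $T_2$ carrying $y$. Indeed, there is $\kappa$ such that this containment holds whenever $R$ is small and $y$ has distance at least $\kappa R$ from the boundary of its carrier. Start with any point of the set and $R=2\rho$. If the condition fails, move $y$ to the nearest point of the boundary of its carrier and replace $R$ by $(\kappa+1)R$. This happens at most $n$ times.

Let $K$ have mesh at most $\eta$, to be chosen below, and apply Proposition~\ref{chambers}. Form a PL manifold $N$ by replacing each chamber $c$ by its collar $\partial c\times[0,1]$ and a copy of $c$, the \emph{core}, attached along $s=1$. The maps $p_c$ and $F_c$ combine to a positive map $F:N\to M$.

Let $o_c$ be the barycentre of $c$. For $0\leq\varepsilon<1$ define $\theta_\varepsilon:N\to M$ by
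\begin{align*}
\theta_\varepsilon(x,s)&=o_c+\big(1-(1-\varepsilon)s\big)(x-o_c)&&\text{on the collar,}\\
\theta_\varepsilon(x)&=o_c+\varepsilon(x-o_c)&&\text{on the core.}
\end{align*}
For $\varepsilon>0$ this is a bi-Lipschitz homeomorphism, so $f=F\circ\theta_\varepsilon^{-1}$ is a Lipschitz branched covering. The map $\theta_0$ collapses each core to a point.

The collars inherit triangulations in which $F$ is simplicial to $T_2$. Triangulate each core so that $F$ is affine on its simplices. For any of these finitely many $n$-simplices $\sigma$, let $\iota_\sigma=(F|_\sigma)^{-1}$. We have two estimates.
\begin{enumerate}
\item[(a)] For $\sigma$ in a collar, $\theta_0\iota_\sigma$ is $C_4\eta$-Lipschitz, with $C_4$ independent of $K$ and $g$. Indeed, it is an inverse branch of one of the fixed maps $P_\tau^\pm$, followed by $(y,s)\mapsto o_c+(1-s)(Ay-o_c)$. Here $A$ is an affine map of the fixed simplex $\tau$ into $c$.
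\item[(b)] For every $\sigma$, the map $(\theta_\varepsilon-\theta_0)\iota_\sigma$ is $C'\varepsilon$-Lipschitz, where $C'$ depends on $F$ but not on $\varepsilon$.
\end{enumerate}

For small $\varepsilon$, all the inverse branches $\theta_\varepsilon\iota_\sigma$ of $f$ are therefore $2C_4\eta$-Lipschitz. Their images form a finite closed cover of $M$, so $f$ multiplies lengths by at least $(2C_4\eta)^{-1}$.

The local index of $f$ may be very large, so diameters need a separate argument. Let $B=B(y,R)$ be a ball as in the second paragraph, and let $V$ be a component of $F^{-1}(B)$. Write $\mathcal C$ for the union of the collars. Since $F|_{\mathcal C}$ is simplicial and non-degenerate, each component of $F^{-1}(B)\cap\mathcal C$ is a union of sets $\iota_\sigma(B\cap F(\sigma))$ sharing one preimage of $y$. By (a), its image under $\theta_0$ has diameter at most $2C_4\eta R$.

The cores are disjoint and $F$ has finite fibres, so $V$ meets at most one core when $R$ is small. If it meets none, it is one of the components just described. If it meets one, then every component of $V\cap\mathcal C$ meets that core, which $\theta_0$ sends to a point. In both cases,
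\[
\diam\theta_0(V)\leq4C_4\eta R.
\]
Let $\nu$ be the total number of simplices $\sigma$. Since $V$ is connected, (b) shows that $\theta_\varepsilon-\theta_0$ varies by at most $2\nu C'\varepsilon R$ on $V$. For small $\varepsilon$ we obtain
\[
\diam\theta_\varepsilon(V)\leq5C_4\eta R\leq5C_3C_4\eta\rho .
\]

Choose $\eta$ so that $2C_4\eta\leq\lambda^{-1}$ and $5C_3C_4\eta\leq\frac12$. Then choose $K$ and $F$, and finally $\varepsilon$. The map $f$ multiplies lengths by at least $\lambda$. There is also $\rho_0>0$ such that every component of the preimage of a set of diameter $\rho\leq\rho_0$ has diameter at most $\rho/2$. By induction, $f$ is expanding with respect to any finite cover by connected open sets of diameter at most $\rho_0$.
\end{proof}

\begin{thm}\label{main}
For a closed simply connected PL manifold of dimension $n\geq2$, the four conditions of Theorem~2 are equivalent.
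\end{thm}

\begin{proof}
Clearly (4) implies (1). Theorem~\ref{eigen} shows that (1) implies (2), and Proposition~\ref{weights} shows that (2) and (3) are equivalent. For $n\geq4$, Proposition~\ref{expand} shows that (2) implies (4).

For $n=2,3$, the manifold is a PL sphere, by the classification of surfaces and the Poincar\'e conjecture. View it as the double of a cube, that is, as $\R^n/\Gamma$, where $\Gamma$ is the orientation-preserving subgroup of the reflection group of the unit cube. For an integer $m\geq2$, the map $x\mapsto mx$ descends to a positive map which multiplies lengths by $m$. Components of iterated preimages of open vertex stars are open vertex stars of finer and finer cubical subdivisions. So (4) holds.
\end{proof}

\section{Applications}\label{applications}

\subsection{Formal manifolds}

\begin{cor}\label{formal}
Every closed simply connected formal PL manifold of dimension at least two admits an expanding branched covering. This applies in dimensions two to six, and to simply connected compact K\"ahler manifolds of positive dimension.
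\end{cor}

\begin{proof}
Formal spaces have positive weights \cite[Theorem~12.7]{Sul}. Closed simply connected manifolds of dimension at most six are formal \cite{NM}, and so are compact K\"ahler manifolds \cite{DGMS}. Apply Theorem~\ref{main}.
\end{proof}

The condition in Theorem~\ref{main} can fail. There are closed simply connected smooth manifolds all of whose self-maps have degree $0$ or $\pm1$ \cite{CL}. By Theorem~\ref{eigen} with $j=n$, they admit no expanding branched covering.

\subsection{Absence of algebraic models}

\begin{cor}\label{betti}
For every $n\geq4$ there are closed simply connected $n$-manifolds with arbitrarily large $b_2$ that admit expanding branched coverings. When $b_2>\binom n2$, such a manifold receives no map of non-zero degree from an $n$-dimensional nilmanifold.
\end{cor}

\begin{proof}
Take $\#_k\mathbb{CP}^2$ for $n=4$, $\#_k(S^2\times S^3)$ for $n=5$, and $(\#_k\mathbb{CP}^2)\times S^{n-4}$ for $n\geq6$. These manifolds are formal and have $b_2\geq k$, so Corollary~\ref{formal} applies. The real cohomology of a nilmanifold is that of its Lie algebra \cite{Nom}, so its second Betti number is at most $\binom n2$. A map of non-zero degree is injective on real cohomology.
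\end{proof}

Thus, for large $k$, these maps are not quotients of affine nilmanifold endomorphisms by any branched covering. By \cite{Kan}, they are not topologically conjugate to uniformly quasiregular maps either.

\end{document}
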